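\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\sA}{\mathsf A}
\newcommand{\sbb}{\mathsf b}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{definition}{\bf Definition}
\newtheorem{corollary}{\bf Corollary}
\newtheorem{example}{\bf Example}

\begin{document}

\title[Hypersurfaces of Small Polar Degree]{Hypersurfaces of Small Polar Degree \\ Boundedness through Reduction Modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the irreducible components of a hypersurface $V(F)\subset\PP^n$ which are not covered by lines have total degree at most $C_n\deg(\nabla F)$, where $C_n$ depends only on $n$. No assumption is made on the singularities, and the linear growth is optimal. In particular, in every dimension, an irreducible homaloidal hypersurface of large degree is covered by lines. It is moreover fibred by dual defective varieties of bounded degree. Both results follow from lower bounds for the number of independent vanishing cycles of an arbitrary projective variety, which we obtain by reducing a $\cD$-module modulo $p$.
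\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\C[x_0,\ldots,x_n]$, $n\ge2$, be a non constant homogeneous polynomial. Its {\bf polar degree} $\deg(\nabla F)$ is the topological degree of the polar map
\[
\nabla F:\PP^n\dashrightarrow\PP^n,\qquad
x\mapsto\left(\frac{\partial F}{\partial x_0}(x):\ldots:\frac{\partial F}{\partial x_n}(x)\right).
\]
When this degree is one, $F$ and its zero locus $V(F)$ are called {\bf homaloidal}. Dimca and Papadima \cite{DP} showed that
\begin{equation}\label{E:DP}
\deg(\nabla F)=(-1)^n\chi\big(\PP^n\setminus(V(F)\cup H)\big)
\end{equation}
for a general hyperplane $H$, so that the polar degree depends only on the set $V(F)$. Fassarella and Pereira \cite{FP} gave an algebro-geometric proof of this invariance and extended it to all the degrees of $\nabla F$.

Behind these works is the problem of describing the hypersurfaces of small polar degree. In the plane, Dolgachev \cite{Do} found that there are just three homaloidal curves, all of degree at most three. More generally, a reduced plane curve of degree $d$ which is not a cone has polar degree at least $\lfloor d/2\rfloor$, see \cite{Pl,Sh}. In higher dimension there is no such bound. Ciliberto, Russo and Simis \cite{CRS} constructed irreducible homaloidal hypersurfaces of arbitrarily large degree in $\PP^n$ for every $n\ge3$. A simple example in $\PP^3$ is the ruled surface defined by $x_0x_3^{d-1}+x_1x_2x_3^{d-2}+x_2^d$, cf. \cite{DS}.

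Boundedness is known to return when the singularities are isolated. Under this hypothesis Huh \cite{Hu} classified the homaloidal hypersurfaces, and Siersma, Steenbrink and Tib\u ar \cite{SST} bounded the degree in terms of the polar degree, assumed to be positive. For arbitrary singularities Siersma and Tib\u ar \cite{ST} bound the polar degree from below by local invariants, but we know of no earlier result which controls the degree.

In this paper we show that lines are the only obstruction to boundedness. Our main result, Theorem \ref{T:main}, says that for every $F$
\[
\sum_{\substack{X\text{ component of }V(F)\\ \text{not covered by lines}}}\deg X\ \le\ C_n\deg(\nabla F),
\]
with $C_n$ depending only on $n$. The linear growth cannot be improved, and $C_n\ge2^{n-1}$. We also describe the components which escape the bound, cf. Theorem \ref{T:structure}. If the degree of a component is large in terms of $n$ and $\deg(\nabla F)$, then it is birationally fibred by dual defective varieties of bounded degree, and a general hyperplane is tangent to at most $\deg(\nabla F)$ fibres.

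Both statements come from results about a projective variety $X$ of any dimension $m\ge1$ and any codimension. Set
\[
v(X)=\dim IH^{m-1}(X\cap H)-\dim IH^{m-1}(X),
\]
where $H$ is a general hyperplane and $IH$ is intersection cohomology with complex coefficients. For smooth $X$ this is the number of independent vanishing cycles of a Lefschetz pencil; see \cite{LS} for the study of manifolds for which it is zero. We prove in Theorem \ref{T:van} that, unless $X$ is covered by lines, its degree is at most $v(X)+1$ times a constant depending only on $m$.

The idea of the proof is the following. The number $v(X)$ is the rank of the Fourier transform of a $\cD$-module, and so it can be computed modulo a large prime $p$. There each fibre of a fibration of $X$ which is tangent to $H$ gives a linear functional on a space of dimension at most $v(X)$. If the fibration absorbs all the curves of small degree, then forms of degree a small fraction of $p$ suffice to tell these functionals apart. The construction of the fibration uses ideas of Campana \cite{Ca}, Ein--K\"uchle--Lazarsfeld \cite{EKL}, Nakamaye \cite{Na} and Hwang--Keum \cite{HK}. The construction of the forms imitates, in characteristic $p$, the method of Angehrn--Siu \cite{AS}. For supports of $\cD$-modules modulo $p$ see \cite{BMR,Ko,Bi}.

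The fibration is constructed in \S\ref{S:fib}. In \S\ref{S:fourier} we express $v(X)$ and $\deg(\nabla F)$ as ranks of Fourier transforms, and in \S\ref{S:mod} we attach a $\cD$-module to a fibration. The central argument is in \S\ref{S:p}, where this module is reduced modulo $p$. The main results are deduced in \S\ref{S:main}, which closes with examples.

\section{Fibrations and Their Exceptional Curves}\label{S:fib}

Varieties and curves are reduced and irreducible, and a {\bf form} is a homogeneous polynomial. Throughout, $X\subset\PP^n$ is a variety of dimension $m$, with $1\le m<n$. A projective variety is {\bf dual defective} if its dual variety is not a hypersurface. By biduality such a variety has positive dimension and is covered by lines.

A {\bf fibration} of $X$ is a closed subvariety $\mathcal X\subset B\times\PP^n$ whose fibres $X_b$, $b\in B$, are varieties, and which projects birationally onto $X$. We write $\pi:X\dashrightarrow B$ for the induced map, and we freely replace $B$ by dense open subsets.

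It is convenient to use generic points in the sense of Weil. Let $K\subset\C$ be a countable algebraically closed field. The {\bf $K$-locus} of a point is the smallest variety defined over $K$ which contains it, and the point is {\bf $K$-generic} in that variety. The group $\mathrm{Aut}(\C/K)$ is transitive on the $K$-generic points of a variety defined over $K$. We write $K\langle y\rangle$ for the algebraic closure of the field generated by $K$ and the coordinates of $y$, using Chow coordinates if $y$ is a variety. We fix such a field $k_0$ over which $X$ is defined, and enlarge it when auxiliary objects are chosen. {\bf Generic} means $k_0$-generic.

\begin{definition}
A fibration has {\bf type} $(e,\Lambda)$ if its fibres have degree at most $e$ and, for every generic $z\in X$, every subvariety $Z\subset X$ through $z$ which is not contained in $X_{\pi(z)}$ satisfies $\deg Z\ge\Lambda\cdot\mult_zZ$.
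\end{definition}

\begin{theorem}\label{T:fib}
Given $m$ and a function $\Lambda:\mathbb N\to\mathbb N$, there is an integer $E$ such that every projective variety of dimension $m$ has a fibration of type $(e,\Lambda(e))$ for some $e\le E$.
\end{theorem}

The base $B$ is allowed to be a point, and in that case $\deg X\le E$.

\subsection{Proof of Theorem \ref{T:fib}}
Let $\lambda$ be a positive integer. A curve $C$ is {\bf $\lambda$-exceptional} at $z$ if $\deg C<\lambda\mult_zC$. We need the following form of the differentiation argument of \cite{EKL}.

\begin{lemma}\label{L:EKL}
Let $Z$ be a projective variety defined over $K$, let $w\in Z$ be $K$-generic, and let $C\subset Z$ be $\lambda$-exceptional at $w$. If $w'\in C$ is $K\langle w,C\rangle$-generic, then every form $S$ of degree $a$ satisfies
\[
\mult_{w'}(S_{|Z})\ge\mult_w(S_{|Z})-a\lambda .
\]
\end{lemma}
\begin{proof}
We may assume that $\nu=\mult_w(S_{|Z})$ is finite and greater than $a\lambda$. Let $U$ be the $K$-locus of $u_0=(w,C)$. Near $u_0$ it is smooth and parametrizes pairs $(w_u,C_u)$, with $w_u$ a smooth point of $Z$ and $C_u$ a curve $\lambda$-exceptional at $w_u$. The forms of degree $a$ having multiplicity at least $\nu$ on $Z$ at $w_u$ make up a vector bundle near $u_0$. Extend $S$ to a local holomorphic section $S_u$ of it.

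A derivative of $S_u$ with respect to $u$, of order at most $\nu-a\lambda$, has multiplicity at least $a\lambda$ at $w_u$. By B\'ezout's Theorem it vanishes on $C_u$. The total space $\mathcal C\subset U\times Z$ of the curves dominates $Z$, so it is smooth and submersive over $Z$ at its $K$-generic point $(u_0,w')$. The directions of $U$ therefore span the normal space of $\mathcal C$ there. It follows that $S_u$, as a section on $U\times Z$, vanishes to order greater than $\nu-a\lambda$ at $(u_0,w')$. Now restrict to $u=u_0$.
\end{proof}

Set $e_0=1$ and define recursively
\[
\lambda_j=\max\{1,\Lambda(e_0),\ldots,\Lambda(e_j)\},\qquad e_{j+1}=(\lambda_0+\cdots+\lambda_j)^m .
\]
We will see that $E=e_m$ works. A {\bf chain} is a sequence $z_0,C_0,z_1,\ldots,C_{j-1},z_j$, where $z_0\in X$ is generic, $C_i\subset X$ is $\lambda_i$-exceptional at $z_i$, and $z_{i+1}\in C_i$ is generic over $k_0\langle z_0,C_0,\ldots,z_i,C_i\rangle$. Put $K=k_0\langle z_0\rangle$ and let $Z_i$ be the $K$-locus of $z_i$. Then $Z_{i+1}$ contains $C_i$, and hence $Z_i$. Choose a chain for which all the inclusions $Z_i\subset Z_{i+1}$ are strict, and which cannot be prolonged with this property. Its length $j$ is at most $m$. The variety $Z=Z_j$ satisfies
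\begin{itemize}
\item[$(*)$] every curve of $X$ which is $\lambda_j$-exceptional at a $K$-generic point of $Z$ is contained in $Z$.
\end{itemize}
Indeed this holds at $z_j$ by maximality, and at the other points by conjugation.

Let $w\in Z$ be $K$-generic. Since $z_0\in Z$, the point $w$ is generic in $X$. We claim that $\phi(Z)=Z$ for every $\phi\in\mathrm{Aut}(\C/k_0)$ with $\phi(z_0)=w$. Let $w=w_0,C'_0,\ldots,w_j$ be the image of the chain under $\phi$, so that $\phi(Z)$ is the $k_0\langle w\rangle$-locus of $w_j$. Composing $\phi$ with an automorphism over $k_0\langle w\rangle$ does not change $\phi(Z)$. We can thus assume that the new chain is algebraically independent from $K\langle w\rangle$ over $k_0\langle w\rangle$. By $(*)$ and induction, each $C'_i$ lies in $Z$ and each $w_i$ is $K$-generic in $Z$. By independence $\phi(Z)$ is also the $K\langle w\rangle$-locus of $w_j$, so it is contained in $Z$. The dimensions agree and the claim follows.

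The claim shows that every automorphism over $k_0$ which fixes $w$ also fixes $Z$. So the Chow point $[Z]$ is rational over $k_0(w)$. Let $B$ be a suitable open subset of the $k_0$-locus of $[Z]$ and let $\mathcal X$ be the universal family. As $([Z],w)$ is a generic point of $\mathcal X$, the projection $\mathcal X\to X$ is birational. We have obtained a fibration whose fibre through $w$ is $Z$.

To bound its degree put $\lambda=\lambda_0+\cdots+\lambda_{j-1}$; if $j=0$ there is nothing to prove. Let $S$ be a form of degree $a$, defined over $K\langle w\rangle$, with $\mult_w(S_{|Z})>a\lambda$. Lemma \ref{L:EKL}, applied $j$ times, gives $S(w_j)=0$, and so $S_{|Z}=0$. Thus the forms of degree $a$ on $Z$ inject into $\cO_{Z,w}/\fm_w^{a\lambda+1}$. Letting $a\to\infty$ we get $\deg Z\le\lambda^{\dim Z}\le e_j$.

Finally let $Z'\ni w$ be a subvariety of $X$ not contained in $Z$. A general one-dimensional linear section of $Z'$ through $w$ has degree $\deg Z'$, has multiplicity at least $\mult_wZ'$ at $w$, and has no component in $Z$. By $(*)$ none of its components is $\lambda_j$-exceptional at $w$. Hence $\deg Z'\ge\lambda_j\mult_wZ'$. By conjugation the same holds at every generic point of $X$. \qed

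\subsection{Fibres Tangent to a Hyperplane}
Consider a fibration defined over $k_0$. Let $\xi=\sum\xi_ix_i$ be a linear form with coefficients algebraically independent over $k_0$. We say that $z\in X$ is {\bf $\xi$-tangent} if $z$ is generic and, for $b=\pi(z)$, the hyperplane $[\xi]$ is a $k_0\langle b\rangle$-generic point of the dual variety $X_b^\vee$.

\begin{lemma}\label{L:height}
There is an integer $c=c(n,e)$ with the following property. Suppose that $\dim B\ge1$, and that the fibres have degree at most $e$ and are not dual defective. Then for every form $T$ not vanishing on $X$ there is a $\xi$-tangent point $z$ with $\mult_z(T_{|X})\le c\deg T$.
\end{lemma}
\begin{proof}
Put $d=\deg X$ and $k=\dim X_b\le m-1$. Take hyperplanes $L_1,\ldots,L_{m-1}$, independent and generic over $k_0\langle\xi,T\rangle$, and put $K=k_0\langle L_1,\ldots,L_{m-1}\rangle$. Let $\Gamma$ be the normalization of the curve $X\cap L_1\cap\ldots\cap L_{m-1}$. Its $K$-generic points are generic in $X$. Sending $z$ to the Chow form of $X_{\pi(z)}$, and to the equation of $X_{\pi(z)}^\vee$, defines two morphisms from $\Gamma$ to projective spaces. Let $a$ and $a^\vee$ be the degrees of the corresponding pull-backs of $\cO(1)$.

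First, $d\le a$. Indeed, let $L_0$ be a $K$-generic hyperplane. Evaluating the Chow form at $(L_0,\ldots,L_k)$ gives a section of the first line bundle. It is not zero, because for $K\langle L_0\rangle$-generic $z\in\Gamma$ the set $X_{\pi(z)}\cap L_1\cap\ldots\cap L_k$ is finite and misses $L_0$. It vanishes at the $d$ points of $\Gamma\cap L_0$.

Second, $a\le c\,a^\vee$. The subvarieties of $\PP^n$ of degree at most $e$ form finitely many families. By biduality, the Chow form of one which is not defective is a constructible function of the equation of its dual. So the set of these equations is a finite union of locally closed pieces, on each of which the Chow form is given by forms without common zeros. We take for $c$ a bound for the degrees of these forms.

The incidence divisor in $\Gamma\times\check\PP^n$, with general fibre $X_{\pi(z)}^\vee$ over $\Gamma$, is reduced and irreducible, and has degree $a^\vee$ over $\check\PP^n$. Its fibre over $[\xi]$ consists of $a^\vee$ distinct points, all $K$-generic in the divisor. Hence $\Gamma$ contains at least $d/c$ points which are $\xi$-tangent. Since $T$ has exactly $d\deg T$ zeros on $\Gamma$, counted with multiplicity, one of these points is as required.
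\end{proof}

\section{Polar Degrees and the Fourier Transform}\label{S:fourier}

Our reference for $\cD$-modules is \cite{HTT}. Let $V=\C^{n+1}$ and let $\sA=\C[x_0,\ldots,x_n]\langle\partial_0,\ldots,\partial_n\rangle$ be its Weyl algebra. For a holonomic $\sA$-module $M$ put
\[
\rk M=\dim_{\C(\partial)}\C(\partial)\otimes_{\C[\partial]}M .
\]
This is the generic rank of the Fourier transform of $M$. It is finite and additive in exact sequences. Let $\widehat X\subset V$ be the cone over $X$, and let $L(X)$ be the simple regular holonomic module corresponding to the intersection complex of $\widehat X$.

\begin{proposition}\label{P:rank}
One has $\rk L(X)=v(X)$ and $\rk\C[x][1/F]=\deg(\nabla F)$.
\end{proposition}
\begin{proof}
Both modules are regular and monodromic. For such a module $M$, with perverse sheaf $P$, the Fourier transform of $M$ corresponds to the Fourier--Sato transform of $P$, see \cite[\S\S6--8]{Br}. Taking the stalk at a general linear form $\xi$ gives
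\[
\rk M=\chi(V,P)-\chi(\{\xi=1\},P).
\]
For $M=\C[x][1/F]$, the sheaf $P$ is the direct image of the constant sheaf of $\{F\neq0\}$, shifted by $n+1$. The first term vanishes because $\C^*$ acts freely on $\{F\ne0\}$, and the result is (\ref{E:DP}).

For $M=L(X)$ put $a_j=\dim IH^j(X)$ and $y=\dim IH^{m-1}(X\cap H)$. The group $IH^j(\widehat X)$ has dimension $a_j-a_{j-2}$ for $j\le m$, and is zero for $j>m$. So the first term is $a_{m-1}-a_m$. We have $\widehat X\cap\{\xi=1\}\cong X\setminus H$. By Poincar\'e duality and the Lefschetz hyperplane theorem for $IH$, the second term is $2a_{m-1}-a_m-y$. The difference is $y-a_{m-1}$.
\end{proof}

The second inequality below should be compared with the last corollary of \cite{FP} and with the formulas of \cite{FM}.

\begin{corollary}\label{C:sum}
If $F_1,\ldots,F_l$ are the distinct irreducible factors of $F$, then
\[
v(V(F_i))\le\deg(\nabla F_i)\qquad\text{and}\qquad\sum_{i=1}^l\deg(\nabla F_i)\le\deg(\nabla F).
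\]
\end{corollary}
\begin{proof}
The module $L(V(F_i))$ is a composition factor of $\C[x][1/F_i]/\C[x]$. The direct sum of these quotients injects into $\C[x][1/F]/\C[x]$, and $\rk\C[x]=0$.
\end{proof}

\section{A $\cD$-module Associated to a Fibration}\label{S:mod}

Fix a fibration of $X$ with fibres of dimension $k$ and degree at most $e$, and with $\beta=\dim B\ge1$. Let $W\subset B\times V$ be the family of the cones $W_b$ over the fibres. After shrinking $B$ and changing linear coordinates on $V$ we can assume that
\begin{enumerate}
\item[(i)] $B$ is smooth and affine, with \'etale coordinates $t_1,\ldots,t_\beta$;
\item[(ii)] $W$ is flat over $B$ with integral fibres, and $\cO(W)$ is finite over the ring $\cO(B)[x_0,\ldots,x_k]$.
\end{enumerate}
For $l>k$ the minimal polynomial of $x_l\in\cO(W)$ over this ring is homogeneous of degree at most $e$. Let $h\in\cO(B)[x_0,\ldots,x_k]$ be the product of the discriminants of these polynomials. It is homogeneous of degree at most $ne^2$, and we can assume that it does not vanish identically on any $W_b$. The open set $W_h=W\cap\{h\ne0\}$ is \'etale over $B\times\C^{k+1}$. So for $u\in\{t_1,\ldots,t_\beta,x_0,\ldots,x_k\}$ the derivation $\partial/\partial u$ acts on $\cO(W_h)$. Implicit differentiation shows that $h\,\partial x_l/\partial u$ is the restriction of some $c_{u,l}\in\cO(B)[x]$.

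Let $\cD$ be the ring of differential operators of $B\times V$, and let $\cA=\cO(B)\otimes\sA$ be the subring of relative operators. The direct image of $\cO(W_h)$ in $B\times V$ is the $\cD$-module
\[
\cP=\bigoplus_\alpha\partial_{k+1}^{\alpha_{k+1}}\cdots\partial_n^{\alpha_n}\,\cO(W_h)\,\delta,\qquad
\partial_u(\varphi\delta)=\frac{\partial\varphi}{\partial u}\,\delta-\sum_{l>k}\partial_l\Big(\frac{\partial x_l}{\partial u}\,\varphi\,\delta\Big).
\]
The operators $\Theta_u=h\partial_u+\sum_{l>k}\partial_l\,c_{u,l}$ satisfy
\begin{equation}\label{E:theta}
\Theta_u(\varphi\delta)=h\,\frac{\partial\varphi}{\partial u}\,\delta\qquad\text{for }\varphi\in\cO(W_h),
\end{equation}
and they belong to $\cA$ when $u$ is one of $x_0,\ldots,x_k$.

The next lemma is a uniform version of Kashiwara's theorem \cite{Ka} on the roots of Bernstein polynomials.

\begin{lemma}\label{L:b}
There is a positive integer $q=q(n,e)$ such that, after shrinking $B$,
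\begin{equation}\label{E:b}
\sbb(s)\,h^s\delta=P(s)\,h^{s+1}\delta
\end{equation}
for some $P\in\cA[s]$ and some monic polynomial $\sbb$ with all its roots in $\frac1q\mathbb Z$.
\end{lemma}
\begin{proof}
It suffices to find the equation over the algebraic closure of $\C(B)$, a field isomorphic to $\C$. So we may work with a single complex cone $Y\subset V$ of degree at most $e$, and a form $h$ of degree at most $ne^2$ such that $Y_h$ is smooth and non empty. Such pairs form finitely many families. By resolution of singularities and noetherian induction there is $q(n,e)$ such that each pair has a resolution $\widetilde Y\to Y$, isomorphic over $Y_h$, on which the divisor of $h$ has simple normal crossings and multiplicities dividing $q$.

Let $\alpha\notin\frac1q\mathbb Z$. The local system defined by $h^\alpha$ on $Y_h$ has non trivial monodromy around every component of this divisor. Its extension by zero then coincides with its full direct image on $\widetilde Y$, and hence also on $V$. Therefore $\cP h^\alpha$ is a simple module.

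Put $M_j=\sA[s]h^{s+j}\delta$. By Bernstein's theorem $s$ has a minimal polynomial $\sbb$ on $M_0/M_1$. Suppose that it has a root $\alpha\notin\frac1q\mathbb Z$, and take $\alpha$ to be the smallest root in its class modulo $\mathbb Z$. For $j\ge1$ the module $M_{-j}/M_{-j+1}$ is killed by $\sbb(s-j)$, which does not vanish at $\alpha$. Hence $M_0/(s-\alpha)M_0=\cP h^\alpha$. This simple module has the non zero quotient $M_0/(M_1+(s-\alpha)M_0)$, which is supported on $h=0$. This is a contradiction.
\end{proof}

Fix an integer $a\ge0$ greater than all the roots of $\sbb$, and set
\[
\gamma=h^a\delta,\qquad\cN=\cA\gamma\subset\cP .
\]
By (\ref{E:b}) we have $\cN=\cA h^j\gamma$ for every $j\ge0$. Since $\partial_{t_i}(h\gamma)\in\cA\gamma$, it follows that $\cN$ is a $\cD$-module. The module $\cP$ is simple over $\cD[1/h]$, so every non zero $\cD$-submodule of it contains some $h^j\gamma$, and hence $\cN$. Thus $\cN$ is the minimal extension, the module corresponding to the intersection complex of $W$.

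\begin{proposition}\label{P:M}
There is a form $g_0$, not vanishing on $X$, such that the class of $g_0\gamma$ generates in $Q=\cN/\sum_i\partial_{t_i}\cN$ a holonomic $\sA$-module $M$ with $\rk M\le v(X)$.
\end{proposition}
\begin{proof}
Let $\overline B$ be a smooth projective compactification of $B$. Let $\overline W\subset\overline B\times V$ be the closure of $W$, and let $\overline\cN$ be the module corresponding to its intersection complex. By the decomposition theorem \cite{BBD}, the cohomology module $\overline Q$ in degree zero of the direct image of $\overline\cN$ in $V$ is semisimple. Since $\overline W\to\widehat X$ is birational and $\C^*$-equivariant, $\overline Q$ is the direct sum of $L(X)$ and of a module supported on a proper closed subcone of $\widehat X$.

The corresponding direct image of $\cN$ is $Q$, and restriction to $B\times V$ gives an $\sA$-linear map $\overline Q\to Q$. Choose a form $g$ which vanishes on that subcone and on the image of $\overline W\setminus W$, but not on $X$. Then $L(X)\to Q$ becomes an isomorphism after inverting $g$. So the class of $g^j\gamma$ lies in the image of $L(X)$ for some $j$. Take $g_0=g^j$ and apply Proposition \ref{P:rank}.
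\end{proof}

\section{Reduction Modulo $p$}\label{S:p}

We keep the notation of \S\ref{S:mod}. Let $q$ and $c$ be given by Lemmas \ref{L:b} and \ref{L:height}, and put
\[
\theta=\theta(n,e)=2n\max\{2qen,\,c\}.
\]
This section is devoted to the following result.

\begin{theorem}\label{T:core}
Suppose that $X$ has a fibration of type $(e,\Lambda)$ with $\dim B\ge1$ and $\Lambda>\theta^m$.
\begin{enumerate}
\item[(a)] If the general fibre is not dual defective, then $\deg X\le\theta^m\,v(X)$.
\item[(b)] If $\Lambda>r\theta^m$ and a general hyperplane belongs to $X_b^\vee$ for at least $r$ points $b\in B$, then $v(X)\ge r$.
\end{enumerate}
\end{theorem}

\subsection{Spreading Out}
Write $M=\sA/J$, with generator $\mu$ corresponding to $g_0\gamma$, and fix finitely many generators of the left ideal $J$. Enlarge $k_0$ so that these and all the objects of \S\ref{S:mod} are defined over a finitely generated subring $R_0\subset k_0$. The presentation of $M$ defines a module $M_{R_0}$. Filter it by the degree in $x$. The associated graded module is finitely generated over the commutative ring $R_0[\partial,x]$. By generic freeness \cite[Theorem 14.4]{Ei} there is a non zero $\rho\in R_0[\partial]$ such that each graded piece, and hence $M_{R_0}$ itself, becomes free over $R_0[\partial][1/\rho]$ after inverting $\rho$. The rank of this free module is $\rk M$.

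Only now do we choose the generic linear form $\xi$, so that $\rho(\xi)\neq0$. Later we will choose finitely many generic points $z\in X$, forms and subvarieties. Let $R\subset\C$ be a finitely generated ring containing $R_0$, the $\xi_i$ and $1/\rho(\xi)$, over which these choices are defined. We enlarge $R$ finitely many times, to make finitely many identities and open conditions hold over it. We then reduce through a homomorphism from $R$ to an algebraically closed field $\kappa$ of large characteristic $p$. The symbol $O(1)$ denotes a quantity bounded independently of this reduction.

Reductions of varieties, points and forms keep their names. We can assume that flatness and finiteness in (ii) survive. For each chosen point $z$, with $b=\pi(z)$, we can also assume that $W_b$ stays integral of the same degree, that $\mathcal X\to X$ is an isomorphism at $z$, that $X$ and $X_b$ are smooth at $z$, and that the chosen forms keep their multiplicities at $z$. In particular $g_0(z)\ne0$. By the choice of $\rho$, the vector space
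\[
\mathsf H=M_\kappa\Big/\sum_i(\partial_i-\xi_i)M_\kappa
\]
has dimension $\rk M\le v(X)$.

Put $\cN_R=\cA_R\gamma\subset\cP$ and $\cN_\kappa=\cN_R\otimes_R\kappa$. This is a module over the ring $\cD_\kappa$ generated by $\cA_\kappa$ and the $\partial_{t_i}$, without divided powers. It may have $h$-torsion, but $\cN_\kappa[1/h]=\cP_\kappa$. The ideal of $W$ kills $\gamma$. The identities (\ref{E:theta}) for $\varphi\in h^a\cO(B_R)[x_0,\ldots,x_k]$, and (\ref{E:b}) for integers $s\ge a$, hold in $\cN_R$ and therefore in $\cN_\kappa$. Finally $\mu\mapsto g_0\gamma$ defines an $\sA_\kappa$-linear map $M_\kappa\to\cN_\kappa/\sum_i\partial_{t_i}\cN_\kappa$.

\subsection{Tangent Fibres Give Functionals}
Let $z$ be a $\xi$-tangent point and $b=\pi(z)$. Translate the $t_i$ so that they vanish at $b$. We write $\fm_b\subset\cO(B_\kappa)$ and $\fm_z\subset\cO_{X_\kappa,z}$ for the maximal ideals, $\fm^{[p]}$ for the ideal generated by the $p$-th powers of the elements of $\fm$, and $t^{p-1}$ for $(t_1\cdots t_\beta)^{p-1}$. Forms are regarded as germs at $z$ after division by a power of a linear form which does not vanish at $z$. Let
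\[
\mathsf E=\kappa[t,x]/(t_1^p,\ldots,t_\beta^p,x_0^p,\ldots,x_n^p).
\]
It is a $\cD_\kappa$-module, where $\cO(B_\kappa)$ acts through its quotient by $\fm_b^{[p]}$, $\partial_{t_i}$ acts as $\partial/\partial t_i$, and $\partial_i$ acts as $\partial/\partial x_i+\xi_i$.

\begin{lemma}\label{L:Phi}
There is a surjective $\cD_\kappa$-linear map $\Phi:\cN_\kappa\to\mathsf E$.
\end{lemma}
\begin{proof}
The centre of $\cD_\kappa$ is generated by the $p$-th powers of the functions and of the $\partial_{t_i},\partial_i$. Its spectrum is canonically the Frobenius twist of $T^*(B\times V)$, and $\cD_\kappa$ is finite over it \cite[\S\S1--2]{BMR}. So $\cN_\kappa$ has a closed support in $T^*(B\times V)$. Over $h\ne0$ this support is the conormal bundle of $W_h$, as one sees in \'etale coordinates in which $W_h$ is a coordinate subspace.

Since $z$ is $\xi$-tangent, $\xi$ annihilates the tangent space of $W_b$ at some point $y$ with $h(b,y)\ne0$. As $W_h$ is smooth over $B$, there is $\tau\in T_b^*B$ such that $(\tau,\xi)$ is conormal to $W_h$ at $(b,y)$. We can assume that this persists over $\kappa$. Now $W_h$ is invariant under the dilations of $V$. Thus $(\epsilon\tau,\xi)$ is conormal to $W_h$ at $(b,\epsilon y)$ for every $\epsilon\in\kappa^*$. Being closed, the support contains the covector $(0,\xi)$ at $(b,0)$.

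By Nakayama's Lemma, the quotient of $\cN_\kappa$ by the corresponding maximal ideal of the centre is not zero. The quotient of $\cD_\kappa$ by this ideal is the matrix algebra $\mathrm{End}_\kappa(\mathsf E)$, and every module over it is a direct sum of copies of $\mathsf E$.
\end{proof}

Taking the coefficient of $t^{p-1}(x_0\cdots x_n)^{p-1}$ is a linear functional on $\mathsf E$ which kills the images of $\partial_{t_i}$ and of $\partial_i-\xi_i$. Composing it with $\Phi$ we obtain a functional
\[
\ell_z:\mathsf H\to\kappa .
\]
The next two lemmas let us decide when it vanishes.

\begin{lemma}\label{L:gen}
If $f\in\kappa[x]$ is a form of degree at most $p/(2qe)$ which does not vanish on $X_b$, then $\gamma\in\sA_\kappa f\gamma+\fm_b\cN_\kappa$.
\end{lemma}
\begin{proof}
Call $\cN'$ the right hand side. It is an $\cA_\kappa$-module. The constant term of the minimal polynomial of $f\in\cO(W_b)$ over $\kappa[x_0,\ldots,x_k]$ is a non zero form $\psi$, of degree $j\le e\deg f\le p/(2q)$, which is a multiple of $f$ in $\cO(W_b)$. Hence $\psi\gamma\in\cN'$.

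For $u\in\{x_0,\ldots,x_k\}$ and any $\varphi\in\kappa[x_0,\ldots,x_k]$, equation (\ref{E:theta}) gives
\[
\Theta_u(\varphi h^i\gamma)=(a+i)\frac{\partial h}{\partial u}\,\varphi h^i\gamma+\frac{\partial\varphi}{\partial u}\,h^{i+1}\gamma .
\]
So $\varphi h^i\gamma\in\cN'$ implies $(\partial\varphi/\partial u)h^{i+1}\gamma\in\cN'$. Since $j<p$, some derivative of order $j$ of $\psi$ is a non zero constant. Therefore $h^j\gamma\in\cN'$.

If $0\le i<j$ and $\alpha$ is a root of $\sbb$, then $q(a+i-\alpha)$ is a positive integer not exceeding $p/2+O(1)$. Hence $\sbb(a+i)\ne0$ in $\kappa$. Applying (\ref{E:b}) with $s=a+j-1,\ldots,a$ we reach $\gamma\in\cN'$.
\end{proof}

\begin{lemma}\label{L:local}
A homogeneous element $S\in\cO(W_\kappa)$ of degree less than $p/e$ lies in $\fm_b^{[p]}\cO(W_\kappa)$ if and only if its germ at $z$ lies in $\fm_z^{[p]}$.
\end{lemma}
\begin{proof}
One implication is clear. By flatness, each graded piece of $\cO(W_\kappa)/\fm_b^{[p]}$ is free over $\kappa[t]/(t_1^p,\ldots,t_\beta^p)$. So if $S$ is not zero in this ring, then its product with some monomial in $t$ equals $t^{p-1}f$, where $f$ is a form of degree $\deg S$ not vanishing on $X_b$. The $t_i$ are part of a regular system of parameters at $z$. If $S\in\fm_z^{[p]}$, it follows that $f_{|X_b}$ lies in the $p$-th power of the maximal ideal of $\cO_{X_b,z}$. This is impossible, because its multiplicity is at most $e\deg f<p$.
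\end{proof}

\begin{definition}
A form $S\in\kappa[x]$ {\bf isolates} $z$ if $S\notin\fm_z^{[p]}$ and $I\cdot S\subset\fm_z^{[p]}$, where $I$ is the ideal of $X_{\pi(z)}$ at $z$.
\end{definition}

\begin{proposition}\label{P:triang}
Let $z_1,\ldots,z_r$ be $\xi$-tangent points. Suppose that, for $p$ large, there are forms $S_1,\ldots,S_r\in\kappa[x]$ of degree at most $p/(3qe)$ such that $S_i$ isolates $z_i$ and lies in $\fm_{z_j}^{[p]}$ for all $j<i$. Then $v(X)\ge r$.
\end{proposition}
\begin{proof}
Let $z$ be one of the points and $S$ one of the forms. Then $g_0$ is a unit at $z$ and $\deg(g_0S)\le p/(2qe)$.

If $S\in\fm_z^{[p]}$, then $g_0S\gamma\in\fm_b^{[p]}\cN_\kappa$ by Lemma \ref{L:local}. So $\Phi(g_0S\gamma)=0$, and $\ell_z$ vanishes on $\kappa[x]S\mu$.

Suppose instead that $S$ isolates $z$. By Lemma \ref{L:local}, $g_0S$ is a non zero element of $\cO(W_\kappa)/\fm_b^{[p]}$ which is killed by every $t_i$. It is therefore equal to $t^{p-1}f$, with $f$ a form of degree $\deg(g_0S)$ not vanishing on $X_b$. Let
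\[
\overline\Phi:\cN_\kappa\to\mathsf E/\fm_b\mathsf E=\kappa[x]/(x_0^p,\ldots,x_n^p)
\]
be the $\cA_\kappa$-linear surjection induced by $\Phi$. Since $\gamma$ generates $\cN_\kappa$ over $\cA_\kappa$, we have $\overline\Phi(\gamma)\ne0$. Lemma \ref{L:gen} then gives $\overline\Phi(f\gamma)\ne0$. As $\Phi(g_0S\gamma)=t^{p-1}\overline\Phi(f\gamma)$, there is a monomial $x^\alpha$ with $\ell_z(x^\alpha S\mu)\ne0$.

We have found elements $\mu_i\in\mathsf H$ with $\ell_{z_i}(\mu_i)\ne0$ and $\ell_{z_j}(\mu_i)=0$ for $j<i$. They are linearly independent, so $r\le\dim\mathsf H\le v(X)$.
\end{proof}

\subsection{Construction of Isolating Forms}
This is the step which uses the type of the fibration.

\begin{lemma}\label{L:cut}
Let $\Sigma$ be a finite set of generic points of $X$, lying in distinct fibres, with $\#\Sigma\cdot\theta^m<\Lambda$. For $p$ large, let $S_0\in\kappa[x]$ be a form which lies outside $\fm_z^{[p]}$ for at least one $z\in\Sigma$. Then $S_0$ divides a form $S$ with
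\[
\deg S\le\deg S_0+m^2p/\theta+O(1)
\]
which isolates one point of $\Sigma$ and lies in $\fm_{z'}^{[p]}$ for all the other points $z'\in\Sigma$.
\end{lemma}
\begin{proof}
We begin in characteristic zero. Let $\cO$ be the semilocal ring of $X$ at $\Sigma$ and $\fm$ its Jacobson radical. For a subvariety $Z\subset X$ meeting $\Sigma$, let $I_Z\subset\cO$ be its ideal. Call $Z$ {\bf terminal} if $Z\subset X_{\pi(z)}$ for some $z\in Z\cap\Sigma$. In this case $Z\cap\Sigma=\{z\}$.

If $Z$ is not terminal, then the type of the fibration gives
\[
\deg Z>\theta^{m}\sum_{z\in Z\cap\Sigma}\mult_zZ .
\]
Comparing the Hilbert function of $Z$ with its Hilbert--Samuel functions at these points, we find a form $g_Z$ of positive degree, not vanishing on $Z$, such that
\[
g_Z\in I_Z+\fm^{\theta\deg g_Z}.
\]
Call {\bf successors} of $Z$ the irreducible components of $Z\cap\{g_Z=0\}$ which meet $\Sigma$. Some product $J_1\cdots J_N$ of ideals of successors, with repetitions allowed, is contained in $I_Z+(g_Z)$. Starting from $X$ and taking successors we get finitely many varieties. We generate their ideals by finitely many forms, and choose $R$ so that all the inclusions above hold over $\kappa$.

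Over $\kappa$ put $\mathfrak q=\bigcap_{z\in\Sigma}\fm_z^{[p]}$, an ideal containing $\fm^{mp}$. We construct pairs $(Z,S)$ with
\[
S\notin\mathfrak q\qquad\text{and}\qquad I_Z\,S\subset\mathfrak q,
\]
starting with $(X,S_0)$. Suppose that $Z$ is not terminal. Whenever $j\theta\deg g_Z\ge mp$ we have $g_Z^jS\in I_ZS+\fm^{mp}\subset\mathfrak q$. Let $j$ be maximal with $S'=g_Z^jS\notin\mathfrak q$. Then
\[
\deg S'\le\deg S+mp/\theta\qquad\text{and}\qquad J_1\cdots J_NS'\subset(I_Z+(g_Z))S'\subset\mathfrak q .
\]
Let $i<N$ be maximal with $J_1\cdots J_iS'\not\subset\mathfrak q$, allowing $i=0$. Multiplying $S'$ by suitable generators of $J_1,\ldots,J_i$, which have degree $O(1)$, we get a form $S''\notin\mathfrak q$ with $J_{i+1}S''\subset\mathfrak q$. The next pair consists of the successor with ideal $J_{i+1}$ and of $S''$.

After at most $m$ steps $Z$ is terminal, say $Z\subset X_{\pi(z)}$. At the other points $z'\in\Sigma$ the ideal $I_Z$ is trivial, so $S\in\fm_{z'}^{[p]}$. Hence $S\notin\fm_z^{[p]}$. Since $I_Z$ contains the ideal of $X_{\pi(z)}$ at $z$, the form $S$ isolates $z$.
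\end{proof}

\subsection{Proof of Theorem \ref{T:core}}
The choice of $\theta$ ensures that, for $p$ large,
\begin{equation}\label{E:num}
\frac{m(m+1)p}{\theta}+O(1)\le\frac p{3qe}\qquad\text{and}\qquad\frac{cmp}\theta+O(1)<p .
\end{equation}

(a) Put $r=\lceil\deg X/\theta^m\rceil$. We choose points $z_1,\ldots,z_r$ and forms $T_1,\ldots,T_r$ inductively, in characteristic zero. Let $i\le r$. Since $(i-1)\theta^m<\deg X$, a count of conditions gives a form $T_i$ of positive degree, not vanishing on $X$, with
\[
\mult_{z_j}({T_i}_{|X})\ge\theta\deg T_i\qquad\text{for all }j<i .
\]
By Lemma \ref{L:height} there is a $\xi$-tangent point $z_i$ with $\mult_{z_i}({T_i}_{|X})\le c\deg T_i$.

Now reduce modulo $p$, and raise $T_i$ to the power $\lceil mp/(\theta\deg T_i)\rceil$. The resulting form has degree $mp/\theta+O(1)$. For $j<i$ it has multiplicity at least $mp$ at $z_j$, so it lies in $\fm_{z_j}^{[p]}$. By (\ref{E:num}) it has multiplicity less than $p$ at $z_i$, so it does not lie in $\fm_{z_i}^{[p]}$. Lemma \ref{L:cut}, with $\Sigma=\{z_i\}$, gives a multiple $S_i$ of it which isolates $z_i$. By (\ref{E:num}) again, $\deg S_i\le p/(3qe)$. Proposition \ref{P:triang} gives $v(X)\ge r$.

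(b) After shrinking $B$, the pairs $(b,H)$ with $H\in X_b^\vee$ form an irreducible variety. By hypothesis its fibre over $[\xi]$ contains $r$ distinct generic points $(b_i,[\xi])$. Choose a $k_0\langle b_i\rangle$-generic point on each $X_{b_i}$. This gives a set $\Sigma$ of $r$ points which are $\xi$-tangent and lie in distinct fibres. Apply Lemma \ref{L:cut} with $S_0=1$, and call $S_r$ the form obtained and $z_r$ the point it isolates. Remove $z_r$ from $\Sigma$ and repeat. The resulting forms satisfy the hypothesis of Proposition \ref{P:triang}, so $v(X)\ge r$. \qed

\section{The Main Result: Boundedness of the Degree}\label{S:main}

\begin{theorem}\label{T:van}
For every $m\ge1$ there is a constant $c_m$ such that every projective variety $X$ of dimension $m$ which is not covered by lines satisfies
\[
\deg X\le c_m\,(v(X)+1).
\]
\end{theorem}
\begin{proof}
A general projection of $X$ to $\PP^{m+1}$ is finite and birational onto its image. It preserves the degree, the intersection cohomology of $X$ and of a general hyperplane section, and the property of not being covered by lines. So we can assume that $n=m+1$.

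Apply Theorem \ref{T:fib} with $\Lambda(e)=\theta(n,e)^m+1$. If the base of the fibration is a point, then $\deg X\le E$. Suppose that it is not. The general fibre is not dual defective, since otherwise $X$ would be covered by lines. Theorem \ref{T:core}(a) then gives $\deg X\le\theta(n,e)^mv(X)$, with $e\le E$.
\end{proof}

\begin{theorem}\label{T:main}
For every $n\ge2$ there is a constant $C_n$ with the following property. If $F\in\C[x_0,\ldots,x_n]$ is any non constant form, and $X_1,\ldots,X_l$ are the irreducible components of $V(F)$ which are not covered by lines, then
\[
\deg X_1+\cdots+\deg X_l\le C_n\deg(\nabla F).
\]
In particular, every irreducible homaloidal hypersurface in $\PP^n$ of degree greater than $C_n$ is covered by lines.
\end{theorem}
\begin{proof}
Write $X_i=V(F_i)$ with $F_i$ irreducible. We first check that $\deg(\nabla F_i)\ge1$. Since $X_i$ is not dual defective, the gradient of $F_i$ restricted to $\widehat X_i$ is an immersion at a general point. By Euler's formula the kernel of the Hessian matrix at that point is tangent to $\widehat X_i$, so it is zero. Thus $\nabla F_i$ is dominant.

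Theorem \ref{T:van} and the first inequality of Corollary \ref{C:sum} now give
\[
\deg X_i\le c_{n-1}(\deg(\nabla F_i)+1)\le2c_{n-1}\deg(\nabla F_i).
\]
Summing over $i$ and using the second inequality, we get the result with $C_n=2c_{n-1}$.
\end{proof}

The same arguments describe the components of large degree.

\begin{theorem}\label{T:structure}
For every $n\ge2$ and $r\ge0$ there is a constant $D=D(n,r)$ with the following property. Let $X\subset\PP^n$ be a variety with $v(X)\le r$, for instance an irreducible component of a hypersurface of polar degree at most $r$. If $\deg X>D$, then $X$ has a fibration over a base of positive dimension such that
\begin{enumerate}
\item the fibres are dual defective varieties of degree at most $D$;
\item a general hyperplane is tangent to at most $r$ fibres.
\end{enumerate}
\end{theorem}
\begin{proof}
Components of hypersurfaces of polar degree at most $r$ have $v(X)\le r$ by Corollary \ref{C:sum}. There are finitely many possibilities for $m=\dim X$, so we may fix it. Apply Theorem \ref{T:fib} with $\Lambda(e)=(r+1)\theta(n,e)^m+1$. Let $D$ be at least $E$, and at least $r\,\theta(n,e)^m$ for every $e\le E$. If $\deg X>D$, then the base is not a point. Part (a) of Theorem \ref{T:core} gives (1), and part (b), applied with $r+1$ in place of $r$, gives (2).
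\end{proof}

The next example shows that the bound of Theorem \ref{T:main} has the right order of growth for every $n$, and that $C_n\ge2^{n-1}$. For $n=2$ it consists of the unions of conics which are extremal in \cite{Pl,Sh}.

\begin{example}\label{Ex:sharp}
On the chart $x_0=1$ put $u_1=x_1$ and $u_{i+1}=x_{i+1}-u_i^2$. Let $P$ be a polynomial in one variable of degree $r\ge1$, with distinct roots, and let $F$ be the homogenization of $P(u_n)$. Then $F$ is reduced of degree $d=2^{n-1}r$, no component of $V(F)$ is covered by lines, and $\deg(\nabla F)=r$.
\end{example}
\begin{proof}
If $\alpha$ is a root of $P$, then the component $u_n=\alpha$ is parametrized by
\[
(u_1,\ldots,u_{n-1})\mapsto(1:u_1:u_2+u_1^2:\ldots:u_{n-1}+u_{n-2}^2:\alpha+u_{n-1}^2).
\]
This is a base point free system of quadrics on $\PP^{n-1}$, and it is an isomorphism onto the affine part of the component. So every curve on the component which meets the chart has even degree.

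Write $F_j=\partial F/\partial x_j$. For $1\le j\le n-1$ we have $F_j/F_n=\prod_{i=j}^{n-1}(-2u_i)$, and these ratios determine $u_1,\ldots,u_{n-1}$ birationally. By Euler's formula, $F_0/F_n$ is the sum of $d\,P(u_n)/P'(u_n)-u_n$ and of a polynomial in $u_1,\ldots,u_{n-1}$. Since $d\ne r$, this rational function of $u_n$ has degree $r$.
\end{proof}

Theorem \ref{T:main} also bounds from below the higher order degrees $\deg_i(\nabla F)$ studied in \cite{FP}, that is, the degrees of the preimages of general linear spaces of dimension $i$.

\begin{corollary}
Let $0\le i\le n-2$. Consider the components of $V(F)$ in which the lines through a general point form a family which is empty or of dimension less than $i$. Their total degree is at most $C_{n-i}\deg_i(\nabla F)$.
\end{corollary}
\begin{proof}
By \cite[\S5]{FP}, $\deg_i(\nabla F)$ is the polar degree of the restriction of $F$ to a general $\PP^{n-i}$. The components in question cut this subspace in distinct irreducible hypersurfaces which are not covered by lines.
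\end{proof}

Our constants are not explicit, because $q$ and $c$ come from noetherian induction. For $n=2$ the best constant in Theorem \ref{T:main} is $2$, by Corollary \ref{C:sum} and the equality $v(X)=\deg X-1$ for curves. We do not know whether the best constant is $2^{n-1}$ for every $n$, that is, whether Example \ref{Ex:sharp} is always extremal.

\end{document}
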